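\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{Projections of norm less than two on $L^1$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the range of a projection of norm less than $2$ on an
$L^1$-space, separable or not, is isomorphic to an $L^1$-space. So is
every Banach space whose dual is $\lambda$-injective for some
$\lambda<2$, and in this statement the constant $2$ is best possible.
\end{abstract}

\section{Introduction}

A Banach space is called an \emph{$L^1$-space} if it is isometric to
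$L^1(\mu)$ for some measure $\mu$; by a theorem of Grothendieck
\cite{Gro}, the range of a contractive projection on such a space is
again one. Pe{\l}czy\'nski \cite{Pel} asked whether the range of an
arbitrary projection is at least isomorphic to an $L^1$-space; see also
\cite{LR}. This is true for projections on $\ell^1(\Gamma)$
\cite{Pel}, \cite{Koe}, for ranges with the Radon--Nikod\'ym property
\cite{LS}, and for separable ranges containing $L^1[0,1]$ \cite{ES}.

Acuaviva \cite{Acu} recently found counterexamples on $L^1[0,1]$ of
norm at most $4+3\sqrt2$. There remains the problem of whether
Grothendieck's theorem is stable, that is, whether the answer is positive
for all projections of norm below some $\lambda>1$. Stability in finite
dimensions is due to Zippin \cite{Zip}, and \cite{DL} establishes it,
for real scalars, up to $\lambda=22/21$. In infinite dimensions we know
of no published result for any $\lambda>1$; the closely related question
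for $\mathcal L_{1,\lambda}$-spaces with $\lambda$ near $1$ is recorded
as open by Alspach \cite{Als}. We solve this problem as follows.

\begin{theo}\label{T1}
If $P$ is a projection on an $L^1$-space and $\|P\|<2$, then the range
of $P$ is isomorphic to an $L^1$-space.
\end{theo}

In particular, an infinite-dimensional separable range is isomorphic to
$\ell^1$ or to $L^1[0,1]$. Section~2 reduces the theorem to a
factorisation result, which is proved in Section~3 by analysing the
representing measure of $P$. In Section~4 we deduce that spaces with a
$\lambda$-injective dual are all isomorphic to $L^1$-spaces if and only
if $\lambda<2$. The same threshold is familiar from the work of Amir
\cite{Amir} and Isbell and Semadeni \cite{IS} on injective
$C(K)$-spaces. We do not decide whether $2$ is also optimal in
Theorem~\ref{T1}.

The number $2$ enters the proof of Theorem~\ref{T1} through the
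following lemma.

\begin{lemma}\label{L1}
Let $P$ and $Q$ be projections on a Banach space with
$\|2Q-P\|\le\beta<2$.

{\rm(a)} $Q$ maps $\ran P$ onto $\ran Q$. If $Q$ is injective on
$\ran P$, then
\begin{equation}\label{e1}
\|y\|\le\frac{\|P\|}{2-\beta}\,\|Qy\|\qquad\forall y\in\ran P .
\end{equation}

{\rm(b)} If $P$ is joined to $Q$ by a norm continuous path of
projections $Q_\zeta$ with $\|2Q_\zeta-P\|\le\beta$, then \eqref{e1}
holds.
\end{lemma}

\begin{proof}
The operator $U=2\,\Id-(2Q-P)$ is invertible,
$\|U^{-1}\|\le1/(2-\beta)$, and $QU=QP$. Hence $x=Q(PU^{-1}x)$ for
$x\in\ran Q$, which gives (a). In (b), the set of $\zeta$ for which
$Q_\zeta$ satisfies \eqref{e1} is nonempty and closed. It is open by
(a), since small perturbations of an operator that is bounded below are
injective.
\end{proof}

Scalars may be real or complex throughout.

\section{Proof of Theorem 1.1}

Fix $\lambda\in[1,2)$ with $\|P\|\le\lambda$, and put $X=\ran P$. The
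letters $c$ and $C$ stand for positive constants that depend only on
$\lambda$ and may change from line to line. We write $Y\prec Z$ if
there are operators $A\colon Y\to Z$ and $A'\colon Z\to Y$ with
$A'A=\Id$ and $\|A\|\,\|A'\|\le C$. By Pe{\l}czy\'nski's decomposition
method \cite{Pel}, if $Z$ is isometric to $\ell^1(Z)$ and
$X\prec Z\prec X$, then the Banach--Mazur distance $d(X,Z)$ is at most
$C$. The \emph{dimension} of a normed space is the least cardinality of
a set with dense span. Recall that an operator $T$ between $L^1$-spaces
has a modulus $|T|$, and that $\|T\|=\|\,|T|^*1\|_\infty$
\cite[Ch.~IV]{Sch}.

We first reduce the theorem to finite measures. Write the ambient space
as $(\bigoplus_{\gamma\in\Gamma}L^1(\mu_\gamma))_1$ with finite measures
$\mu_\gamma$. The image of each summand under $P$ lies in the band
generated by one function, so it involves only countably many summands.
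We can therefore partition $\Gamma$ into a transfinite sequence of
countable sets $\Gamma_\alpha$ such that the bands $L_{<\alpha}$
corresponding to $\bigcup_{\alpha'<\alpha}\Gamma_{\alpha'}$ are
$P$-invariant. Let $\Pi_\alpha$ be the band projection given by
$\Gamma_\alpha$. Then the $P_\alpha=\Pi_\alpha P\Pi_\alpha$ and
$Q=\sum_\alpha P_\alpha$ are projections. On $\ran\Pi_\alpha$ we have
$2Q-P=(2\Pi_\alpha-\Id)P$, whence $\|2Q-P\|\le\lambda$.

We claim that \eqref{e1}, with $\beta=\lambda$, holds on every
$P(L_{<\alpha})$. This passes to limit ordinals by density. Suppose it
holds for $\alpha$, and let $y\in P(L_{<\alpha+1})$ satisfy $Qy=0$. Then
$\Pi_\alpha y=P_\alpha y=0$, so $y\in P(L_{<\alpha})$ and $y=0$. Now
Lemma~\ref{L1}(a), applied on $L_{<\alpha+1}$, completes the induction.
Thus $X$ is isomorphic to $(\bigoplus_\alpha\ran P_\alpha)_1$. If there
are infinitely many nonzero finite-dimensional summands, we collect them
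in countably infinite groups; finitely many do no harm. It now suffices
to show that, for $\sigma$-finite measures, an infinite-dimensional $X$
is within distance $C$ of an $L^1$-space.

By Maharam's theorem (see \cite{Lac}) we may then assume that $P$ acts
on $L^1(\Omega,\mu)$, where $\Omega=\{0,1\}^I$ for an infinite set $I$
and $\mu$ is the usual measure on the product $\sigma$-algebra. For
$J\subset I$ let $\Omega_J=\{0,1\}^J$, and let $\E_J$ be the conditional
expectation onto $L^1(\Omega_J)$. We identify subsets of $\Omega_J$ with
their preimages in $\Omega$. For an infinite cardinal $\kappa$ put
$L_\kappa=L^1(\{0,1\}^\kappa)$; this space is isometric to
$\ell^1(L_\kappa)$ and to each of its nonzero bands.

An operator $T$ on $L^1(\mu)$ is represented by the measure $m_T$ on
$\Omega^2$ given by
\[
m_T(A\times B)=\int_B T1_A\,d\mu .
\]
We have $|m_T|=m_{|T|}$, and the marginals of this measure have
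densities $|T|^*1$ and $|T|1$. Put $\|T\|_0=|m_T|(\Omega^2)$. For a
bounded measurable $\varphi$ on $\Omega^2$, let $\varphi\cdot T$ be the
operator represented by $\varphi\,m_T$. For infinite $\kappa$ define
\[
\J_\kappa=\Bigl\{T:\ \inf_{|J|<\kappa}\|T-\E_JT\|_0=0\Bigr\}.
\]
This is the $\|\cdot\|_0$-closure of the set of operators whose range
has dimension less than $\kappa$. Here is the main step of the proof.

\begin{prop}\label{P2}
If $P\notin\J_\kappa$, then $L_\kappa\prec X$.
\end{prop}

Granting this, let $\kappa$ be the least infinite cardinal with
$P\in\J_\kappa$. Choose sets $J_n$ with $|J_n|<\kappa$ and
$\|P-\E_{J_n}P\|_0\to0$. There is a partition $(A_n)$ of $\Omega$ such
that $|P-\E_{J_n}P|^*1\le1/4$ a.e.\ on $A_n$. The operator
$Tf=\sum_n\E_{J_n}P(1_{A_n}f)$ satisfies $\|P-T\|\le1/4$, so $PT$ is
within $1/2$ of the identity on $X$. Consequently
\[
X\prec\Bigl(\bigoplus_n L^1(\Omega_{J_n})\Bigr)_1 .
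\]
If $\kappa=\aleph_0$, then $X\prec\ell^1$, and $\ell^1\prec X$ by
\cite{Pel}. If $\tau=\max\{\aleph_0,\sup_n|J_n|\}<\kappa$, then
$X\prec L_\tau$, and $L_\tau\prec X$ by Proposition~\ref{P2}. In both
cases we are done.

In the remaining case there are infinite cardinals
$\kappa_1<\kappa_2<\dots<\kappa$ such that
$X\prec Z=(\bigoplus_nL_{\kappa_n})_1$, and we must show that
$Z\prec X$. Take $U\colon X\to Z$ and $U'\colon Z\to X$ with $U'U=\Id$,
$\|U\|\le1$ and $\|U'\|\le C$. Let $\Pi_{(l,l']}$ project $Z$ onto the
summands with $l<n\le l'$, and let $\eps>0$.

Given $l\ge1$, put $\tau=\kappa_{l+1}$. Proposition~\ref{P2} yields a
contraction $A\colon L_\tau\to X$ with a left inverse of norm at most
$C$. The kernel of $\Pi_{(0,l]}UA$ is the annihilator of at most
$\kappa_l$ bounded functions, and there is a coordinate on which none of
them depends. So this kernel contains the functions that are odd in that
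coordinate. These form a contractively complemented isometric copy of
$L_\tau$, and we may thus assume $\Pi_{(0,l]}UA=0$. Next,
$|\Pi_{(l',\infty)}UA|^*1\to0$ in $L^1$ as $l'\to\infty$. After
restricting $A$ to a nonzero band we may also assume
$\|\Pi_{(l',\infty)}UA\|\le\eps$ for some $l'>l$.

Inductively we obtain $l_0<l_1<\dots$, cardinals $\tau_n\ge\kappa_n$,
and contractions $A_n\colon L_{\tau_n}\to X$ with left inverses $A_n'$
such that
\[
\|A_n'\|\le C,\qquad \|UA_n-\Pi_{(l_{n-1},l_n]}UA_n\|\le\eps .
\]
On $Z'=(\bigoplus_nL_{\tau_n})_1$, the composition of
$(y_n)\mapsto\sum A_ny_n$ with
$x\mapsto(A_n'U'\Pi_{(l_{n-1},l_n]}Ux)_n$ is within $C\eps$ of the
identity. For small $\eps$ this gives $Z\prec Z'\prec X$, and the
theorem follows. \qed

\section{Proof of Proposition 2.1}

We are going to find a substantial part of $P$ that commutes with
multiplication by the functions measurable for a large $\sigma$-algebra.
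Put
\[
m=|m_P|,\qquad\theta=\frac{\lambda+2}2,\qquad z=\frac{2-\theta}8,\qquad
G=\sum_{j=0}^\infty\theta^{-j}|P|^j .
\]
Such series are the usual tool for changes of density, cf.\ \cite{Weis}.
Note that $\|G\|\le C$, $\Id\le G$ and $|P|\le G|P|\le\theta G$.

\begin{lemma}\label{L2}
If $0\le w\in L^\infty(\mu)$ and $|P|^*w\le\theta w$, then
\[
\int|y|\,w\,d\mu\le C\int|y(s)|\,w(s)^z\,w(t)^{1-z}\,dm(s,t)
\qquad\forall y\in X .
\]
\end{lemma}

\begin{proof}
Passing to $w+\eps$, we may assume that $w$ is bounded away from $0$. We
work in $L^1(w\mu)$, where $\|P\|\le\theta$. The projections
$Q_\zeta=w^{-\zeta}Pw^\zeta$, $0\le\zeta\le z$, form a norm continuous
path. With $r=w(s)/w(t)$ we have $2Q_\zeta-P=(2r^\zeta-1)\cdot P$ and
$|2r^\zeta-1|\le1+2zr$. Hence
\[
\|(2Q_\zeta-P)f\|_{L^1(w\mu)}\le\int|f(s)|\bigl(w(t)+2zw(s)\bigr)\,dm
\le(\theta+4z)\|f\|_{L^1(w\mu)} .
\]
As $\theta+4z<2$, Lemma~\ref{L1}(b) gives
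$\|y\|_{L^1(w\mu)}\le C\|Q_zy\|_{L^1(w\mu)}$, and the assertion follows.
\end{proof}

We need the Hellinger affinity
$H(\rho,\sigma)=\int\sqrt{d\rho\,d\sigma}$ of two finite positive
measures, cf.\ \cite{Kak}. It vanishes exactly when $\rho\perp\sigma$.
It is the decreasing limit of the affinities of the restrictions to any
increasing net of $\sigma$-algebras that generates the given one. For a
positive operator $T$ and an at most countable $J\subset I$, let
$(T^J_s)_{s\in\Omega}$ be a measurable family of measures on $\Omega_J$,
of mass at most $\|T\|$, with $T^J_s(A)=(T^*1_A)(s)$ a.e. Put
\[
k_T^J(s,t)=H(T_s^J,T_t^J).
\]

For a finite positive measure $\pi$ on $\Omega^2$, let $\pi^{(j)}$ be
the distribution of $(s_0,s_j)$ for the (unnormalised) Markov chain
$s_0,t_1,s_1,\dots,t_j,s_j$ in which all pairs $(s_{i-1},t_i)$ and
$(s_i,t_i)$ have distribution $\pi$. If $\pi=g\,m$, then
$\pi^{(j)}\ll m^{(j)}$. Indeed, let $g_1,g_2$ be the densities of the
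marginals of $\pi$ with respect to those of $m$. Then the chain for
$\pi$ has density
\[
g_1(s_0)\prod_{i=1}^j
\frac{g(s_{i-1},t_i)\,g(s_i,t_i)}{g_1(s_{i-1})\,g_2(t_i)}
\]
with respect to the chain for $m$. Put
$\bar m=m_G+\sum_{j\ge1}2^{-j}m^{(j)}$, and define $k_T=k_T^J$ for a
countable $J$ that minimises $\int k_T^J\,d\bar m$. Then, for every at
most countable $J'$,
\begin{equation}\label{e2}
k_T\le k_T^{J'}\quad\bar m\text{-a.e., with equality if }J'\supset J .
\end{equation}

Call a measurable set $N\subset\Omega^2$ \emph{admissible} if
$G_0=1_{N^c}\cdot G$ satisfies $G_0|P|\le\theta G_0$.

\begin{lemma}\label{L3}
If $N$ is admissible, $G_1=1_N\cdot G$ and $k=k_{G_1}$, then
\[
\|1_N\cdot P\|\le C\,\bigl\|k\cdot|P|\bigr\|^{2z}.
\]
\end{lemma}

\begin{proof}
Let $0<a<\|1_N\cdot P\|$ and $0<\eps<1$. The set
$B=\{|1_N\cdot P|^*1>a\}$ has positive measure. Consider the conjugate
of $dm_P/dm$, restricted to $N\cap(B\times\Omega)$. Approximating it in
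$L^1(m_G)$, we find a function $\varphi$ that depends on only finitely
many coordinates of the second variable and satisfies
\[
|\varphi|\le1_{B\times\Omega},\qquad
\Bigl|\int\varphi\,dm_P\Bigr|>a\mu(B),\qquad
\int|\varphi|\,dm_{G_0}<\eps\mu(B).
\]
For any finite $F\subset I$ containing these coordinates, write
$\varphi(s,t)=\sum_A\varphi_A(s)1_A(t)$, where $A$ runs through the
atoms of $\Omega_F$. Put
\[
y_A=P\varphi_A,\qquad u_A=G_0^*1_A,\qquad v_A=G_1^*1_A,\qquad
w_A=u_A+v_A\ge1_A .
\]
Then $|P|^*u_A\le\theta u_A$ and $|P|^*w_A\le\theta w_A$. By
Lemma~\ref{L2},
\begin{equation}\label{e3}
a\mu(B)\le\sum_A\int|y_A|w_A\,d\mu
\le C\sum_A\int|y_A(s)|\,w_A(s)^zw_A(t)^{1-z}\,dm .
\end{equation}
We split the right hand side by means of
\[
w_A(s)^zw_A(t)^{1-z}\le v_A(s)^zv_A(t)^{1-z}
+u_A(s)^zw_A(t)^{1-z}+w_A(s)^zu_A(t)^{1-z}.
\]
For $x_A=u_A$ or $x_A=w_A$, both $\int|y_A(s)|x_A(s)\,dm$ and
$\int|y_A(s)|x_A(t)\,dm$ are at most $4\int|\varphi_A|x_A\,d\mu$.
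Moreover,
\[
\sum_A\int|\varphi_A|u_A\,d\mu<\eps\mu(B),\qquad
\sum_A\int|\varphi_A|w_A\,d\mu\le\|G\|\mu(B).
\]
By H\"older's inequality the last two terms of the splitting contribute
at most $C\eps^z\mu(B)$ to \eqref{e3}. For the first term we use
$|y_A|\le f:=|P|1_B$ and, again by H\"older's inequality,
\[
\sum_Av_A(s)^zv_A(t)^{1-z}\le\|G\|^{1-2z}\,k_{G_1}^F(s,t)^{2z}.
\]
Let $F$ increase to a sufficiently large countable set, and then let
$\eps\to0$. Since $\|f\|\le2\mu(B)$, we arrive at
\[
a\mu(B)\le C\int f(s)\,k^{2z}\,dm
\le C\Bigl(\int f(s)\,k\,dm\Bigr)^{2z}\mu(B)^{1-2z}
\le C\,\bigl\|k\cdot|P|\bigr\|^{2z}\mu(B).\qedhere
\]
\end{proof}

The next lemma turns overlapping measures into coinciding points. It is
an iterated form of the correlated sampling of Kleinberg and Tardos
\cite{KT} and Holenstein \cite{Hol}. For countably infinite $J$, let
$\mathcal D_n$ be the partition of $\Omega_J$ by the first $n$
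coordinates.

\begin{lemma}\label{L4}
Let $(\nu_s)_{s\in S}$ be a measurable family of probability measures on
$\Omega_J$, and let $m'$ be a finite positive measure on $S^2$. There is
a random map $h\colon S\to\Omega_J$, jointly measurable in $s$ and the
random parameter, such that each $h(s)$ has distribution $\nu_s$ and
\[
\int\mathbb P\bigl(h(s)=h(t)\bigr)\,dm'
\ge\frac13\int\|\nu_s\wedge\nu_t\|\,dm' .
\]
\end{lemma}

\begin{proof}
Let $(D_i,\xi_i)_{i\ge1}$ be independent and uniformly distributed on
$\mathcal D_n\times[0,1]$. Given a probability vector $p$ on
$\mathcal D_n$, select the first $D_i$ with $\xi_i<p(D_i)$. The selected
cell has distribution $p$. Two vectors $p,q$ select the same cell with
probability at least
\[
\frac{\|p\wedge q\|}{\|p\vee q\|}\ge
\max\bigl\{\tfrac12\|p\wedge q\|,\ 1-\|p-q\|\bigr\}.
\]
Carry this out independently at levels $n_1<n_2<\dots$, first with the
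vector given by $\nu_s$, and subsequently with $\nu_s$ conditioned on
the cell selected last. The cells shrink to a point $h(s)$ with
distribution $\nu_s$.

The selections for $s$ and $t$ agree at level $n_1$ with probability at
least $\frac12\|\nu_s\wedge\nu_t\|$. They first differ at level
$n_{j+1}$ with probability at most $e_{n_j}(s,t)$, where
\[
e_n(s,t)=\sum_{D\in\mathcal D_n}\min\{\nu_s(D),\nu_t(D)\}\,
\bigl\|\nu_s(\,\cdot\,|D)-\nu_t(\,\cdot\,|D)\bigr\|\le2 .
\]
Let $\eta=\nu_s+\nu_t$, $f=d\nu_s/d\eta$ and
$f_n=\E_\eta(f|\mathcal D_n)$. On a cell $D$ charged by both measures,
the difference of the conditional measures has $\eta$-density
$(f-f_n)/\bigl(f_n(1-f_n)\eta(D)\bigr)$. Hence
$e_n(s,t)\le2\|f-f_n\|_{L^1(\eta)}\to0$. By dominated convergence we can
make $\sum_j\int e_{n_j}\,dm'$ as small as we please.
\end{proof}

Now suppose that $P\notin\J_\kappa$. The proof of the proposition has
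five steps.

\medskip\noindent{\em Step 1: removing the part of $G$ in $\J_\kappa$.}
We have $\|ST\|_0\le\|S\|\,\|T\|_0$ and
$\|TS\|_0\le\|\,|S|1\|_\infty\|T\|_0$, and every $S$ is the
$\|\cdot\|_0$-limit of the operators $1_{\{|S|1\le n\}}S$. It follows
that $\J_\kappa$ is a two-sided ideal. Approximation by linear
combinations of indicators of rectangles then shows that $\J_\kappa$ is
stable under $T\mapsto\varphi\cdot T$.

Hence there is an $m_G$-essentially smallest set $N$ with
$G_0=1_{N^c}\cdot G\in\J_\kappa$, and $G_1=1_N\cdot G$ satisfies
\begin{equation}\label{e4}
m_{G_1}\perp m_S\qquad\forall S\in\J_\kappa .
\end{equation}
Since $G_0|P|\in\J_\kappa$ and $G_0|P|\le\theta G$, the set $N$ is
admissible. Put $P_1=1_N\cdot P$. Then $P-P_1\in\J_\kappa$, so
$P_1\ne0$ and $P_1^2-P_1\in\J_\kappa$. By \eqref{e4} we get
$|P_1|\le|P_1^2|$ and thus $\|P_1\|\ge1$. With $k=k_{G_1}$,
Lemma~\ref{L3} now gives $\|k\cdot|P|\|\ge c$.

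\medskip\noindent{\em Step 2: the set $N'=\{k>0\}$ is admissible.}
Put $G_0'=1_{\{k=0\}}\cdot G$. As $G_0'|P|\le\theta G$, we only have to
show that $k=0$ a.e.\ for $m_{G_0'|P|}$. This measure is the
$(s,r)$-marginal of the measure $\omega$ on triples $(s,t,r)$ defined by
\[
\omega(A_1\times A_2\times A_3)
=\int_{A_3}G_0'\bigl(1_{A_2}|P|1_{A_1}\bigr)\,d\mu .
\]
Take a countable $J$ such that $k=k^J_{G_1}$ and $N$ depends only on
coordinates in $J$. Write $\rho_s=(G_1)^J_s$, and let
$N_s\subset\Omega_J$ be the section of $N$ at $s$. It carries $\rho_s$
for almost every $s$, whereas
\[
\int(G_0)_t^J(N_s)\,dm(s,t)=m_{G_0|P|}(N)=0 .
\]
Choose sets $M_{s,t}\subset N_s$ such that $\rho_t(M_{s,t})=0$ and
$\rho_s\ll\rho_t$ off $M_{s,t}$; differentiating along $(\mathcal D_n)$
makes this choice jointly measurable. Then $G_t^J(M_{s,t})=0$ for
$m$-almost all $(s,t)$. The same holds for
$G^2=\sum_j(j+1)\theta^{-j}|P|^j$ in place of $G$, so that
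\[
\int\rho_r(M_{s,t})\,d\omega\le\int(G^2)^J_t(M_{s,t})\,dm=0 .
\]
By the definition of $G_0'$ we also have $\rho_r\perp\rho_t$
$\omega$-a.e. Together these facts give $\rho_r\perp\rho_s$
$\omega$-a.e., as required.

Since $k\le\|G\|1_{N'}$, Step~1 shows that $\|1_{N'}\cdot P\|\ge c$. Put
$G'=1_{N'}\cdot G$ and $k'=k_{G'}$. A second application of
Lemma~\ref{L3} gives
\begin{equation}\label{e5}
\bigl\|k'\cdot|P|\bigr\|\ge c .
\end{equation}

\medskip\noindent{\em Step 3: sampling.}
Enlarge $J$, keeping it countable, so that $k'=k^J_{G'}$ and so that
$G_1^*1_A$ depends only on coordinates in $J$ for every clopen
$A\subset\Omega_J$. Fix a version of $\rho_s=(G_1)_s^J$ that depends
only on these coordinates. Then $\rho_x$ is defined for every
$x\in\Omega_J$. On $\Omega'=\{s:(G')_s^J\ne0\}$ let $\nu_s$ be the
normalisation of $(G')^J_s$. By the definition of $N'$, almost every
$\nu_s$ is carried by $\{x:H(\rho_s,\rho_x)>0\}$.

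By \eqref{e5} there is a set $B$ of positive measure on which
$(k'\cdot|P|)^*1\ge c$. Let $m'$ be the restriction of $m$ to
$(B\times\Omega)\cap\Omega'^2$. Its mass is at most $2\mu(B)$, and
$\int k'\,dm'\ge c\mu(B)$. Since
$\|\nu_s\wedge\nu_t\|\ge\frac12H(\nu_s,\nu_t)^2\ge c\,k'(s,t)^2$, it
follows that $\int\|\nu_s\wedge\nu_t\|\,dm'\ge c\mu(B)$.
Lemma~\ref{L4} and Fubini's theorem yield a measurable map
$h\colon\Omega'\to\Omega_J$ such that
\begin{equation}\label{e6}
H(\rho_s,\rho_{h(s)})>0\qquad\text{for almost all }s\in\Omega'
\end{equation}
and such that $\Delta=\{(s,t)\in\Omega'^2:h(s)=h(t)\}$ satisfies
$m'(\Delta)\ge c\mu(B)$. Put $P_0=1_\Delta\cdot P$. Then
$\|P_0\|>2c_0$ for some $c_0>0$ that depends only on $\lambda$.

\medskip\noindent{\em Step 4: the common $\sigma$-algebra.}
Let $\pi=|m_{P_0}|$, with marginals $p\mu$ and $q\mu$; note that
$p\le2$. Let $\mathcal S$ and $\mathcal T$ be the $\sigma$-algebras on
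$\Omega^2$ generated by $s$ and by $t$, each together with the
$\pi$-null sets, and put $\CC=\mathcal S\cap\mathcal T$. A
$\CC$-measurable function $y$ can be read both as a function of $s$ on
$\{p>0\}$ and as a function of $t$ on $\{q>0\}$. For bounded $y$ we then
have
\begin{equation}\label{e7}
P_0(yf)=y\,P_0f\qquad\forall f\in L^1(\mu).
\end{equation}
Define contractions $\Phi,\Psi\colon L^1(\mu)\to L^1(\CC,\pi)$ by
\[
\Phi f=\E_\CC\bigl((f/p)(s)\bigr),\qquad
\Psi f=\E_\CC\bigl((f/q)(t)\bigr).
\]
We claim that $L^1(D,\CC,\pi)$ has dimension at least $\kappa$ whenever
$D\in\CC$ and $\pi(D)>0$.

For finite $F\subset I$ consider the function
$U_F(s)=(\sqrt{v_A(s)}\,)_A$ with values in a Euclidean space, where
$v_A=G_1^*1_A$ and $A$ runs through the atoms of $\Omega_F$. Thus
$\langle U_F(s),U_F(t)\rangle=k^F_{G_1}(s,t)$. If $F\subset J$, we take
$v_A(s)=\rho_s(A)$; then $U_F\circ h$ is defined, bounded by
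$\|G\|^{1/2}$ and $\CC$-measurable. By \eqref{e6},
\[
0<\int_DH(\rho_s,\rho_{h(s)})\,d\pi
\le\int_D\langle U_F,U_F\circ h\rangle\,d\pi
\le C\,\|\E_\CC(1_DU_F)\|_2 .
\]
So there is $\delta>0$ such that
\begin{equation}\label{e8}
\|\E_\CC(1_DU_F)\|_2^2\ge\delta
\end{equation}
for all finite $F\subset J$.

Let us extend \eqref{e8} to all finite $F\subset I$. The operator
$R=\E_{\mathcal S}\E_{\mathcal T}\E_{\mathcal S}$ is a positive
semidefinite contraction on $L^2(\pi)$ whose fixed space is $L^2(\CC)$.
Hence the numbers
\[
\langle R^j(1_DU_F),1_DU_F\rangle=\int1_D(s)\,k_{G_1}^F\,d\pi^{(j)}
\]
decrease to the left hand side of \eqref{e8} as $j\to\infty$. Letting
$F$ increase to $J$, we get $\int1_D(s)\,k\,d\pi^{(j)}\ge\delta$ for
every $j$. Since $\pi^{(j)}\ll\bar m$, the extension follows from
\eqref{e2}.

If the claim failed, the positive operator $Sf=G_1(p\,1_D\Phi f)$ would
belong to $\J_\kappa$. But $S^*1_A=1_D\E_\CC v_A$ on $\{p>0\}$, so
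Jensen's inequality and \eqref{e8} give
\[
H(m_{G_1},m_S)=\inf_F\sum_A\int\sqrt{v_A\,S^*1_A}\,d\mu
\ge\frac12\inf_F\sum_A\int_D\sqrt{v_A}\;\E_\CC\sqrt{v_A}\,d\pi
\ge\frac\delta2 .
\]
This contradicts \eqref{e4} and proves the claim.

\medskip\noindent{\em Step 5: factorisation.}
We localise $P$ near $\Delta$, in the manner of Kalton \cite{Kal}. Let
$\Delta_n$ consist of the pairs in $\Omega'^2$ for which $h(s)$ and
$h(t)$ lie in the same cell of $\mathcal D_n$. These sets decrease to
$\Delta$, so $\|1_{\Delta_n\setminus\Delta}\cdot P\|_0\to0$. Hence there
are an $n$, the preimage $W$ under $h$ of a cell of $\mathcal D_n$, and
a set $B'\subset W\cap\{p>2c_0\}$ of positive measure on which
$|1_{\Delta_n\setminus\Delta}\cdot P|^*1\le c_0$. For $f$ supported in
$B'$, the function $P_0f$ is supported in $W$ and
\begin{equation}\label{e9}
\|1_WPf-P_0f\|\le c_0\|f\| .
\end{equation}

Choose $e$ supported in $B'$ with $\|P_0e\|>2c_0\|e\|$, and choose $b$
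with $|b|\le1_W$ and $bP_0e=|P_0e|$. The functions $\Phi|e|$ and
$\Psi|P_0e|$ have integrals $\|e\|$ and $\|P_0e\|$. Therefore
\[
D=\bigl\{\Psi|P_0e|>2c_0\,\Phi|e|\bigr\}\in\CC
\]
has positive measure. By \eqref{e7}, $\Psi|P_0e|$ vanishes where
$\Phi|e|$ does, so $\Phi|e|>0$ on $D$. Thus $Vy=ye/\Phi|e|$ defines an
isometry from $Y=L^1(D,\CC,\pi)$ into $L^1(B')$. Again by \eqref{e7},
\[
\Psi(bP_0Vy)=\frac{\Psi|P_0e|}{\Phi|e|}\,y\qquad\forall y\in Y .
\]
In view of \eqref{e9}, the operator $y\mapsto1_D\Psi(bPVy)$ is
invertible on $Y$, and its inverse has norm at most $1/c_0$. So
$Y\prec X$. By Step~4 and Maharam's theorem, $Y$ has a band isometric to
$L_{\kappa'}$ for some $\kappa'\ge\kappa$. Hence
$L_\kappa\prec Y\prec X$. \qed

\section{Spaces whose duals are injective}

A Banach space is \emph{$\lambda$-injective} if it is the range of a
projection of norm at most $\lambda$ in every space containing it.
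Grothendieck \cite{Gro} characterised the $L^1$-spaces as the spaces
with a $1$-injective dual. We now determine how far this extends in the
isomorphic setting.

\begin{theo}\label{T2}
If $X^*$ is $\lambda$-injective for some $\lambda<2$, then $X$ is
isomorphic to an $L^1$-space. This fails for $\lambda=2$.
\end{theo}

The link with Theorem~\ref{T1} is the next proposition. Recall that the
bidual of an $L^1$-space $L$ decomposes as $L^{**}=L\oplus_1L_s$
\cite[Ch.~IV]{HWW}.

\begin{prop}\label{P4}
Let $Y$ be a closed subspace of an $L^1$-space $L$, and let
$1\le\lambda<2$. If there is a projection $Q$ of $L^{**}$ onto
$Y^{\perp\perp}$ with $\|Q\|\le\lambda$, then there is a projection of
$L$ onto $Y$ of norm at most $\lambda$.
\end{prop}

\begin{proof}
Let $x=f+u\in Y^{\perp\perp}$ with $f\in L$ and $u\in L_s$. We first
show that
\begin{equation}\label{e10}
\|Qf-f\|\le(\lambda-1)\|u\| .
\end{equation}
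We may assume $f\notin Y$. Goldstine's theorem, applied to the span of
$Y$ and $f$, gives a net $u_i=y_i-a_if$ with $y_i\in Y$,
$\|u_i\|\le\|u\|$ and $u_i\to u$ weak$^*$. Testing on $Y^\perp$ shows
that $a_i\to1$. Decompose $Qf-f=g+g_s$ with $g\in L$ and $g_s\in L_s$.
Then $Qu_i=u_i-a_ig-a_ig_s$, and so
\[
\lambda\|u\|\ge\liminf_i\|u_i-a_ig\|+\|g_s\|
\ge\|u-g\|+\|g_s\|=\|u\|+\|Qf-f\| .
\]

Define $T$ on $Y^{\perp\perp}$ by $Tx=Qf$. By \eqref{e10}, $T$ is a
contraction, $\|Tx-x\|\le\lambda\|u\|$, and the $L_s$-component of $Tx$
has norm at most $(\lambda-1)\|u\|$. Therefore $T^n$ converges to a
contractive projection $T^\infty$ of $Y^{\perp\perp}$ onto
$Y^{\perp\perp}\cap L=Y$. The restriction of $T^\infty Q$ to $L$ is the
desired projection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Embed $X^*$ isometrically in some $\ell^\infty(\Gamma)$ and take
adjoints. This gives an $L^1$-space $L$ and operators $A\colon X\to L$
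and $B\colon L\to X^{**}$ such that $\|A\|\,\|B\|\le\lambda$ and $BA$ is
the canonical embedding. Let $\tilde B\colon L^{**}\to X^{**}$ be the
weak$^*$ continuous extension of $B$. Then $\tilde BA^{**}=\Id$, so
$A^{**}\tilde B$ is a projection onto $A(X)^{\perp\perp}$ of norm at
most $\lambda$. Proposition~\ref{P4} and Theorem~\ref{T1} yield the
first assertion.

For the second we use Lindenstrauss's example \cite{Lin}, the kernel $K$
of a metric surjection $q\colon\ell^1\to L^1[0,1]$. There is a
contractive projection $\Pi$ of $\ell^\infty$ onto
$K^\perp=q^*(L^\infty)$. Then $\Id-\Pi$ induces a right inverse, of norm
at most $2$, of the quotient map $\ell^\infty\to K^*$. So $K^*$ is
$2$-injective. If $K$ were isomorphic to an $L^1$-space, it would be
complemented in its bidual. By the lifting theorem of \cite{Lin}, $q$
would then have a right inverse, and $L^1[0,1]$ would embed in $\ell^1$,
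which is impossible.
\end{proof}

Thus, for $\lambda<2$, the following spaces are isomorphic to
$L^1$-spaces, whatever their density:
\begin{itemize}
\item duals of $\lambda$-complemented subspaces of $C(K)$-spaces, by
Theorem~\ref{T1} applied to the adjoint projection;
\item $\mathcal L_{1,\lambda}$-spaces, whose duals are
$\lambda$-injective by the usual compactness argument. This answers the
question in \cite{Als} for $p=1$.
\end{itemize}

\end{document}
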